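# Posted prices in random order: Θ(log log log m) for submodular buyers and Θ(log log m) for XOS buyers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the competitive ratio of posted item prices for combinatorial auctions with $m$ items in the secretary model. It is $\Theta(\log\log\log m)$ for submodular buyers and $\Theta(\log\log m)$ for XOS buyers. This answers negatively, for both classes, the open question of whether a constant ratio is possible. The submodular upper bound uses exponential pricing. It gives a universally truthful polynomial-time mechanism that improves exponentially on the best known approximation, $O(\log\log m)$, even in the offline setting.

## 1. Introduction

**Model.** There are $m$ items and a known number of buyers with monotone valuations satisfying $v(\emptyset)=0$. A valuation is *XOS* if it is a maximum of nonnegative additive functions, called clauses. Submodular valuations are XOS. The valuations are worst-case, and the buyers arrive in uniformly random order.

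Before each arrival, a *pricing mechanism* posts a price in $[0,\infty]$ for every item, with price $\infty$ for sold items. The buyer takes a utility-maximizing bundle. She breaks ties by a fixed rule depending on her valuation and the prices, and takes nothing if her best utility is zero. The mechanism may then query her valuation and use the answers to set later prices. Its *ratio* is the worst case of $\mathrm{OPT}/\mathbb E[\text{welfare}]$.

A buyer cannot affect her own prices, so pricing mechanisms are universally truthful. By shuffling the buyers, they also apply offline.

**Previous results.** For truthful mechanisms making polynomially many value and demand queries, the ratio for submodular and XOS buyers was successively improved to $O(\log^2m)$ [DNS06], $O(\log m\log\log m)$ [D07], $O(\log m)$ [KV12], $O(\sqrt{\log m})$ [D16], $O((\log\log m)^3)$ [AS19] and $O((\log\log m)^2)$ [AKS21]. The best known bound for both classes, offline or in random order, is $O(\log\log m)$, due to Rubinstein and Singla [RS26].

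Without incentive constraints, constant ratios are achievable in random order [KRTV13, DKLRS24]. Ghuge, Singla and Wang [GSW25] call it a major open question whether posted prices can achieve a constant. To our knowledge, no superconstant lower bound was known.

**New results.**

**Theorem 1.** For submodular buyers there is a pricing mechanism with ratio $O(\log\log\log m)$. It runs in polynomial time with value and demand queries.

**Theorem 2.** For submodular buyers, every pricing mechanism has ratio $\Omega(\log\log\log m)$.

**Theorem 3.** For XOS buyers, every pricing mechanism has ratio $\Omega(\log\log m)$.

The lower bounds allow randomization, unlimited computation, and full knowledge of past buyers' valuations. In the hard instances, any one buyer's total value is within the welfare bound we prove. The bounds therefore persist if the mechanism may also offer all remaining items as one bundle, as in [RS26]. In particular, Theorem 3 matches their upper bound. Whether a truthful mechanism of another form can efficiently achieve a constant remains open.

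**Techniques and credit.** The Exponential Pricing algorithm of [GSW25], designed for large supplies, makes a price exponential in actual consumption minus scheduled consumption. Values cap the price, so consumption cannot run far ahead of schedule. We apply this rule to the *step size* of a price search, and use it with a zero schedule to keep cheap substitutes in stock.

Multiplicative price updates go back to [AAP93, BGN03]. We also use random serving of buyers [KV12], per-item price search [AS19], revenue–utility accounting [FGL15], and sampled threshold greedy in the spirit of [KMVV13]. The lower bounds use secret sharing and are inspired by fingerprinting attacks in adaptive data analysis [HU14].

Logarithms are base 2. We write $v(Y\mid S)=v(S\cup Y)-v(S)$, and $w(S)=\sum_{j\in S}w_j$ for a vector $w$. We use Hoeffding's inequality: the mean of $s$ samples from a population in $[0,1]$, with or without replacement, errs by at least $\delta$ with probability at most $2e^{-2s\delta^2}$.

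## 2. Proof of Theorem 1

Searching among $K$ candidate prices will cost a factor $O(\log K)$. We show that submodular buyers with access to cheap substitutes spend little at large markups over a learnable base price. Large markups then need only be guessed up to a constant power, so $K=O(\log\log m)$ candidates suffice.

### 2.1 Exponential pricing of the step size

Give an item a ladder of increasing prices, on rungs $1,\dots,K$, such that it is never demanded on rung $K$. Let $\kappa=\lceil\log K\rceil$ and divide time into $4\kappa$ epochs. Start with $u=d=0$.

- Quote rung $\min\{K,u+2^d\}$.
- When the item is demanded, set $u\leftarrow u+2^d$ and then $d\leftarrow d+1$.
- After each epoch, set $d\leftarrow\max\{0,d-1\}$.

**Lemma 4.** The item is demanded at most $5\kappa$ times. If $1\le g<K$ and it is never demanded on a rung $\ge g$, then its rung is at most $g$ throughout at least half of the epochs.

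*Proof.* A demand requires $2^d<K$, so always $d\le\kappa$. There are at most $4\kappa$ decrements, hence at most $5\kappa$ demands.

Under the second hypothesis, always $u<g$. If the rung exceeds $g$ during an epoch, it stays there until the epoch ends, with $2^d>g-u\ge1$. Returning to this value of $d$ requires a demand that raises $u$ by $2^{d-1}$, and this can happen at most once. So each $d\in\{1,\dots,\kappa\}$ accounts for at most two such epochs. ∎

### 2.2 Reduction to a known scale

By adding worthless items and simulating zero-valued buyers at random positions, we may assume that $m$ is large and that all group sizes are integers.

**Proposition 5.** Given $V>0$ such that all single-item values are at most $4mV$, a pricing mechanism obtains expected welfare $\Omega\big((\mathrm{OPT}-V/8)/\log\log\log m\big)$.

To deduce Theorem 1, sell nothing to the first half of the buyers, and let $V$ be their largest single-item value. On the second half, with equal probabilities, either price every item at $V$ or run Proposition 5.

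Let buyers 1 and 2 have the two largest values $V_1\ge V_2$ of $\max_jv_i(\{j\})$.

Suppose $V_1>4mV_2$. With probability at least $1/4$, buyer 2 is in the first half and buyer 1 is not. At the uniform price $V=V_2$, only buyer 1 buys. She obtains value at least $v_1([m])-mV_2\ge\mathrm{OPT}-2mV_2\ge\mathrm{OPT}/2$.

Otherwise, Proposition 5 applies whenever buyer 1 or 2 is in the first half. For each buyer, with probability at least $1/4$ this happens while she is in the second half. As $V\le\mathrm{OPT}$, the expected welfare is $\Omega\big((\tfrac14-\tfrac18)\mathrm{OPT}/\log\log\log m\big)$.

It remains to prove Proposition 5. Scale so that $V=1$, and assume $\mathrm{OPT}\ge1/8$.

### 2.3 The mechanism

Let $n$ be the number of buyers and $\lambda=\lceil\log(8m^2)\rceil$. Each item independently joins *pool* $P_h$ with probability $1/(10\lambda)$ for each $h\in[\lambda]$. With the remaining probability $0.9$ it is a *main* item.

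Each buyer $i$ receives independent uniform coins $r_{ij}\in\mathbb Z_{4^\lambda}$, one per item. Given thresholds $(\tau_j)$, her *$h$-greedy set* $S_i^h$ is built from $\emptyset$ by scanning $j=1,\dots,m$:

- Let $w_{ij}^h$ be her marginal value for $j$ given the current set.
- Say that she *$h$-wants* $j$ if $w_{ij}^h\ge\tau_j$.
- Add $j$ if she $h$-wants it, $j\in P_h$, and $4^h$ divides $r_{ij}$.

The first $n/10$ buyers form $G_1$, the next $n/10$ form $G_2$, and the next $n/100$ form $G_3$. Only buyers in $G_3$ ever see finite prices.

**Phase 1.** For each $h$, start all thresholds at $1/m$. Compute the $h$-greedy sets of $G_1$ in order, doubling an item's threshold each time it is $h$-wanted. Thus each item is $h$-wanted at most $\lambda$ times in $G_1$.

Every buyer outside $G_1$ draws an independent uniform index $t\in[n/10]$. Her greedy sets use the thresholds faced by the $t$-th buyer. These sets are computed for $G_2$; for later buyers they appear only in the analysis.

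**Phase 2.** Set the base prices
$$b_j=\max\Big\{1/m,\ \max_{i\in G_2,\,h\in[\lambda]}4^{-h}w_{ij}^h\Big\}.$$
Let $\Delta=\lceil C\log\lambda\rceil$ for a large constant $C$. Main item $j$ gets the ladder $b_j2^{e_1},\dots,b_j2^{e_K}$, whose exponents are
$$-\Delta,\ -\Delta+1,\ \dots,\ \Delta,\ \tfrac54\Delta,\ (\tfrac54)^2\Delta,\ \dots$$
up to the first one exceeding $\lambda$. The top price exceeds $8m$, so it is never demanded. Also $K=O(\log\lambda)$, so $\kappa=O(\log\log\log m)$.

**Phase 3.** Divide $G_3$ into $4\kappa$ equal epochs. Each pool item has a price $\pi_j$, initially $1/m$. For buyer $i$, form a vector $p^i$ as follows.

- An unsold main item has its current ladder price.
- An unsold $j\in P_h$ has price $\pi_j$ if $2^h$ divides $r_{ij}$.
- All other prices are infinite.

With probability $a=1/(50\kappa)$, post $p^i$. Otherwise post infinite prices. In either case, learn her demand $D_i$ at $p^i$ and use it to update the ladders.

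Also query her demand at the $4^\lambda=O(m^4)$ price vectors obtained by adding a common shift to all her coins $r_{ij}$. For $j\in P_h$, let $f_{ij}\in[0,1]$ be $2^h$ times the fraction of shifts in which she demands $j$. Update $\pi_j\leftarrow(1+f_{ij})\pi_j$.

The expected welfare is $a\,\mathbb E\sum_{i\in G_3}v_i(D_i)$. In particular,
$$\mathbb E\sum_{i\in G_3}p^i(D_i)\le\mathrm{OPT}/a.\tag{1}$$

### 2.4 Analysis

For submodular $v$, a set $S$, and $w_j=v(j\mid S\cap[j-1])$, we have
$$v(S)=w(S),\qquad v(S')\ge w(S')\ \text{ for }S'\subseteq S,\qquad v(S\cup Y)\le w(S)+w(Y).\tag{2}$$

Fix an optimal allocation $(O_i)$ of all items. For $j\in O_i$, call $i$ the *owner* of $j$ and put $q_j=v_i(j\mid O_i\cap[j-1])$. Then $\sum_jq_j=\mathrm{OPT}$. Moving one item cannot improve the allocation, so $v_i(j\mid O_i)\le q_j$ for all $i,j$. Hence
$$v_i(Y)\le v_i(O_i)+q(Y)\quad\text{for all }Y.\tag{3}$$

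Let $\mu_j^h$ be the expected number of buyers outside $G_1$ who $h$-want $j$, given the pools and the buyers and coins of $G_1$.

**Lemma 6.**

(a) With probability at least $0.99$, all $\mu_j^h$ are $O(\lambda)$. Call this event $\mathcal E$.

(b) For each $h$, $\mathbb E\sum_iv_i(S_i^h)=O(\lambda)\,\mathrm{OPT}$.

(c) $\mathbb E\sum_jb_j=O(\lambda^3)\,\mathrm{OPT}$.

*Proof.* Fix $h,j$. Let $X_t$ indicate that the $t$-th buyer of $G_1$ $h$-wants $j$, and let $x_t$ be its expectation given the past. Each buyer outside $G_1$ had probability at least $1/n$ of arriving at step $t$. Therefore $\mu_j^h\le10\sum_tx_t$.

Since $\sum_tX_t\le\lambda$, we get $\mathbb E\mu_j^h\le10\lambda$. Also $\mathbb E[e^{-X_t}\mid\text{past}]\le e^{-x_t/2}$, so $\mathbb E\exp(\frac12\sum_tx_t)\le e^\lambda$. Markov's inequality and a union bound over the $m\lambda$ pairs give (a).

In expectation, each item lies in at most $11\lambda$ of the sets $S_i^h$. Summing (3) gives (b).

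For (c), let $W_j^h$ be the sum of $w_{ij}^h$ over the buyers in $G_1\cup G_2$ who $h$-want $j$. Each doubling raises a threshold by at most the corresponding $w_{ij}^h$, and a buyer who does not want $j$ has $w_{ij}^h$ below the final threshold. Thus
$$\max_{i\in G_2}w_{ij}^h\le1/m+W_j^h.$$
The marginals and wants for $j$ depend only on the order, the indices, and the pool labels and coins of earlier items. So
$$\mathbb E\sum_jW_j^h=10\lambda4^h\,\mathbb E\sum_{i\in G_1\cup G_2}v_i(S_i^h).$$
Multiply by $4^{-h}$, apply (b), and sum over $h$. ∎

For $i\in G_3$, let $Y_i^h$ consist of the main items $j\in D_i$ with $p_j^i\ge2w_{ij}^h$.

**Lemma 7.** $\mathbb E\big[\mathbf 1_{\mathcal E}\sum_{i\in G_3}p^i(Y_i^h)\big]=O(\lambda^22^{-h})\,\mathrm{OPT}$.

*Proof.* Drop the indices $i,h$ for a moment. Let $S'$ be the unsold part of $S$ when $i$ arrives. Its items have their pool prices in $p$. Comparing $D$ with $(D\setminus Y)\cup S'$, then using submodularity and (2), gives
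$$p(Y)\le v(Y\mid S')+p(S')\le w(Y)+w(S\setminus S')+p(S').$$
As $w(Y)\le p(Y)/2$,
$$p(Y)\le2w(S\setminus S')+2p(S').\tag{4}$$

Let $\mathcal F$ comprise the entire arrival order, the pools, and the randomness of $G_1\cup G_2$. Given $\mathcal F$, buyer $i$'s greedy set and marginals are independent of the state at her arrival. By shift invariance, for $j\in P_h$,
$$\mathbb E[f_{ij}\mid\mathcal F,\text{past}]=2^h\Pr[j\in D_i\mid\mathcal F,\text{past}].\tag{5}$$

A demanded item costs at most $4m$, so always $\pi_j\le8m$. Since $1+f\ge2^f$ on $[0,1]$, it follows that $\sum_if_{ij}\le\lambda$. By (5), given $\mathcal F$, item $j\in P_h$ is sold with probability at most $\lambda2^{-h}$. With Lemma 6(b), the first terms of (4) therefore have expected sum $O(\lambda^22^{-h})\,\mathrm{OPT}$.

Each update raises $\pi_j$ by $\pi_jf_{ij}$. By (5) and (1), the final prices satisfy
$$\mathbb E\sum_{j\in P_h}\pi_j\le1+2^h\,\mathrm{OPT}/a.$$
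On $\mathcal E$, we have $\sum_{i\in G_3}\Pr[j\in S_i^h\mid\mathcal F]\le4^{-h}\mu_j^h=O(\lambda4^{-h})$. Pool prices only rise, and $1/a=O(\lambda)$. So on $\mathcal E$, the second terms of (4) also contribute $O(\lambda^22^{-h})\,\mathrm{OPT}$ in expectation. ∎

*Proof of Proposition 5.* Call item $j$ *regular* if:

1. $\mathcal E$ holds, $j$ is main, its owner arrives after $G_3$, and it is never sold;
2. $w_{ij}^h\le4^hb_j$ for all $i\in G_3$ and all $h$;
3. $q_j\ge2^{1-\Delta}b_j$.

By Lemma 4, a main item is sold with probability at most $5\kappa a=0.1$. So condition 1 fails with probability at most $0.01+0.1+0.21+0.1$. The numbers $\max_h4^{-h}w_{ij}^h$ are exchangeable over the positions in $G_2\cup G_3$, so condition 2 fails with probability at most $1/11$. By Lemma 6(c), the items violating condition 3 have expected $q$-weight at most $0.04\,\mathrm{OPT}$ when $C$ is large. Regular items thus have expected weight at least $0.44\,\mathrm{OPT}$.

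For a regular item, let $g<K$ be the highest rung priced at most $q_j/2$. There are three cases.

*Case A: it is never demanded on a rung $\ge g$.* By Lemma 4, it is quoted at most $q_j/2$ for at least $n/200$ steps before its owner arrives. Given the past, each remaining buyer is next with probability at least $1/n$. Also $v_i(D_i)-p^i(D_i)\ge\sum_{j\in O_i}(q_j-p_j^i)_+$ by (2). Summing over steps, the expected total utility is at least $1/400$ of the expected weight of these items.

*Case B: it is demanded on a rung $\ge g$, and $e_g<\Delta$.* Then it contributes at least $q_j/4$ to $\sum_ip^i(D_i)$.

*Case C: some buyer $i$ demands it on a rung $\ge g$, and $e_g\ge\Delta$.* Put $h=\lfloor(e_g-1)/2\rfloor$. Then $p_j^i\ge2\cdot4^hb_j\ge2w_{ij}^h$, so $j\in Y_i^h$. By maximality of $g$,
$$q_j<2b_j2^{5e_g/4}\le4\cdot2^{h/2}p_j^i.$$
By Lemma 7, for large $C$ these items have expected weight at most
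$$\sum_{h\ge(\Delta-3)/2}O(\lambda^22^{-h/2})\,\mathrm{OPT}\le0.04\,\mathrm{OPT}.$$

Cases A and B therefore have expected weight at least $0.4\,\mathrm{OPT}$. Adding utility and payments gives $\mathbb E\sum_iv_i(D_i)\ge\mathrm{OPT}/1000$. The expected welfare is at least $a\,\mathrm{OPT}/1000$. ∎

## 3. Tools for the lower bounds

Notation starts afresh here. Let $n$ be a large power of two and $K=2^{8n}$. We construct random instances on which every deterministic mechanism loses a factor $\Omega(n)$. Averaging extends this to randomized mechanisms, and worthless items extend it to other values of $m$.

The idea is that a coalition $T$ of buyers knows a prefix of the binary expansion of each item's value level. Prices that use this knowledge reveal it to the next buyer $k$. She then acts on the knowledge of $T+k$, and takes items that are worth much more to someone else.

### 3.1 One more digit

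Identify $z\in\{0,\dots,K-1\}$ with its $8n$ bits, most significant first. Obtain $z^{(r)}$ by setting all bits after the $r$-th zero to zero. Here $z^{(0)}=0$, and $z^{(r)}=z$ if $z$ has fewer than $r$ zeros. The sequence $z^{(r)}$ is nondecreasing, and each term determines the earlier ones.

**Lemma 8.** Let $z$ be uniform, let $r\le2n$, and let $f(y,x)\in[0,1]$ be nondecreasing in $x$. Then
$$\mathbb Ef(z^{(r)},z)\le2\,\mathbb Ef(z^{(r)},z^{(r+1)}-1)+e^{-n}.$$

*Proof.* Except with probability $e^{-n}$, $z$ has more than $r$ zeros. In that case, insert a 1 after its $r$-th zero (at the front if $r=0$) and drop the last bit. The resulting $\tilde z$ satisfies $\tilde z^{(r)}=z^{(r)}$ and $\tilde z^{(r+1)}>z$. The map is at most two-to-one. ∎

### 3.2 Envelopes

There are $N$ distinguished buyers, called *players*. The items are divided into *markets* $1,\dots,R$, and each item has a *type*. For every $S\subseteq[N]$, a type has an *$S$-view*, which determines its $T$-view for all $T\subseteq S$. Two types are *$i$-neighbours* if their $S$-views agree whenever $i\notin S$.

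A *role* is a type with at most one label. A label says either "owned by player $k$" or "in a specified block of player $k$". All roles in a block have the same type and market. In each market, a fixed list of roles is assigned to the items by an independent uniformly random bijection.

An *envelope* for player $k$ about market $c$ consists of the following.

- A set $T\subseteq[N]-k$.
- A *message*: a bit string of fixed length, determined by the $(T+k)$-views of the items of market $c$.
- For each $i\in T$, an ordered pair of $i$-neighbours, a market $c_i<c$, and an independent uniform *key* as long as the message.
- For each bit $r$ of that key, two equal-sized blocks of player $k$ in market $c_i$, of the first and second type respectively. The first block is *named* $r$ and the second $1-r$.
- The *ciphertext*, which is the XOR of the message and all the keys.

Player $k$'s *data* consist of the $\{k\}$-views of all items, her owned items and unpaired blocks with their types, her paired blocks identified only by their names, and her ciphertexts. Her valuation will depend only on her data.

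For $S\subseteq[N]$, let $I_S$ comprise the data of the players in $S$ and the $S$-views of all items. An item is *free* if it has no label of a player in $S$. A *class* consists of the free items of one market with one $S$-view.

**Lemma 9.** Given $I_S$, the roles within each class are uniformly permuted.

*Proof.* For each envelope of a player in $S$ with $T\not\subseteq S$, fix some $i\in T\setminus S$ and call its key the *pad*. Condition on $I_S$ without the ciphertexts, and on all keys of these players' envelopes other than the pads. The claim then holds by symmetry.

The pads remain jointly uniform and independent of the free roles. Indeed, flipping a pad bit while exchanging the roles of its two blocks changes nothing we conditioned on.

Ciphertexts with $T\subseteq S$ are already determined. Any other ciphertext, about market $c$, is its pad XOR a function of the free roles and the pads of envelopes about markets later than $c$. Taking them in decreasing order of $c$ shows that they are jointly uniform, whatever the free roles are. Conditioning on them therefore preserves the claim. ∎

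Fix a deterministic mechanism and an arrival order. If $S$ is the set of players preceding $k$, the prices posted to $k$ are determined by $I_S$. By Lemma 9, each unlabelled role and each role owned by $k$ sits on a uniform item of its class. Each block of $k$ is a uniform subset of its class.

### 3.3 Accounting

Some types will be *victim* types, whose items have a *nominal value*. Each victim type in each market has the same total nominal value. Let $\mathcal V$ be the grand total. Each player owns a $1/(2N)$ fraction of every victim type and values those items additively at their nominal values. Thus $\mathrm{OPT}\ge\mathcal V/2$.

Let $X_k$ be the nominal value of her own items that player $k$ buys. Let $Y_k$ be the nominal value of the unlabelled victim items that she buys. We will prove
$$\mathbb EX_k\le\frac8n\,\mathbb EY_k+O\Big(\frac{\mathcal V}{nN}\Big).\tag{6}$$
Since $\sum_kY_k\le\mathcal V$, this gives $\sum_k\mathbb EX_k=O(\mathcal V/n)$. All other sources of welfare will also total $O(\mathcal V/n)$.

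## 4. Proof of Theorem 2

### 4.1 A submodular buyer who reads prices

A *question* consists of three sets of items, its *sides* $0,1,2$, each with an integer *quota*. The *cost* of a side is the least total price of a quota of its items.

**Lemma 10.** Let $L$ be large. Take at most $L^3$ questions with quotas in $[L^4,L^7]$, and a set $C$, with all sides and $C$ disjoint. For every choice $\xi$ of one side per question, let $A(\xi)\subseteq C$ have size at most $L^2$. There is a monotone submodular valuation on these items, bounded by $L^{53}$, with the following property.

Suppose all prices are at least 1 and each question has a side of cost at most $L^8$. Then for every demand set $D$ there is a choice $\xi$ such that:

(i) each chosen side costs at most $L^3$ more than the cheapest side of its question;

(ii) $D$ contains every item of $A(\xi)$ priced below $L/2$.

*Proof.* Let side $\sigma$ of question $b$ be $Z_{b\sigma}$, with quota $k_{b\sigma}$. Put
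$$d_{b\sigma}(S)=(k_{b\sigma}-|S\cap Z_{b\sigma}|)_+,\qquad U(S)=\sum_b\prod_\sigma d_{b\sigma}(S).$$
If $U(S)>0$, let $\psi(S)=L^3$. Otherwise choose $\xi$ with all $d_{b\xi_b}(S)=0$, and let
$$\psi(S)=L\,|A(\xi)\setminus S|\prod_b\prod_{\sigma\ne\xi_b}\frac{d_{b\sigma}(S)}{k_{b\sigma}}.$$
If $\xi$ is not unique, every choice gives zero. Thus $\psi$ is well defined, nonincreasing, and takes values in $[0,L^3]$.

Nonnegative nonincreasing supermodular functions are closed under sums and products. Hence $U$ is supermodular, and so is $\psi$ on the supersets of any set with $U=0$. Define
$$G=L^{28}U+\psi,\qquad\beta=1-L^{-12},\qquad H(S)=\beta^{|S|}G(S),\qquad v(S)=H(\emptyset)-H(S).$$
Then $v$ is monotone, and $v\le L^{53}$ because $U\le L^{24}$.

For distinct $i,j\notin S$, write $\nabla G=G(S)-G(S+i)-G(S+j)+G(S+i+j)$. Then
$$\beta^{-|S|}\nabla H=\beta^2\nabla G+\beta(1-\beta)\big(2G(S)-G(S+i)-G(S+j)\big)+L^{-24}G(S).$$
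The middle term is nonnegative. If $U(S)=0$, then $\nabla G\ge0$. Otherwise $\nabla G\ge-2L^3$ and the last term is at least $L^4$. So $\nabla H\ge0$, and $v$ is submodular.

A demand set $D$ minimizes $p(D)+H(D)$. Buying the cheapest quota of every question shows that the minimum is at most $2L^{11}$. Hence $|D|\le2L^{11}$, so $\beta^{|D|}\ge1/2$, and so $U(D)=0$. Choose $\xi$ accordingly.

Switching to a quota of another side keeps $U=0$, and hence $0\le H\le L^3$. This gives (i).

Removing an item of an unchosen side raises $H$ by at most $L^3(L^{-4}+L^{-12})<1$, so $D$ contains no such item. Adding a missing item of $A(\xi)$ therefore lowers $H$ by at least $L/2$. This gives (ii). ∎

### 4.2 Types

Set
$$N=K^6,\qquad\rho=nK/N,\qquad R=nN,\qquad\eta=N^{-3},\qquad\Gamma=N^4.$$
A type is a triple $(z,e,t)$ with
$$z\in\{0,\dots,K-1\},\qquad e\in[1/\rho]^N,\qquad t\in\{\bot,0,\dots,K-1\}^N.$$
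There are at most $N^{2N}$ types. The victim types are those with no $\bot$. The coordinate $t_k$ is the only level at which player $k$ may bid on the item, which keeps her gadgets disjoint.

Call $s$ a *jump* if $e_s=1$, and let $J(s)$ count the jumps in $[s]$. The type is *$(y,s)$-flagged* if $y\in\{z^{(0)},\dots,z^{(J(s))}\}$. Let $s_y(S)=|\{i\in S:t_i=y\}|$.

The $S$-view consists of $(t_i)_{i\in S}$ and, for all $y$ and $s\le s_y(S)$, whether the type is $(y,s)$-flagged. Types differing only in $t_i$ are $i$-neighbours.

For $k\notin T$, a type is a *$(T,k)$-target* if $t_k=y\ne\bot$ and it is $(y,s_y(T)+1)$-flagged. This is determined by its $(T+k)$-view, and it implies $z\ge y$.

**Lemma 11.** Let $\omega$ be the $T$-view of a uniform victim type. If $f(\omega,x)\in[0,1]$ is nondecreasing in $x$, then
$$\mathbb Ef(\omega,z)\le\frac{4N}n\,\mathbb E\big[\mathbf 1_{(T,k)\text{-target}}\,f(\omega,t_k-1)\big]+O(1/n).$$

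*Proof.* Let $s^-$ and $s^+$ be the least and greatest of the counts $s_y(T)$. Condition on $(t_i)_{i\in T}$ and on $e_1,\dots,e_{s^-}$, and put $r=J(s^-)$. Since $s^-\le N/K$, the Hoeffding and Chebyshev inequalities give $s^+-s^-\le K^4$ and $r\le2n$, except with probability $O(1/n)$. Assume both.

Let $\omega_0$ be the view that results when $(s^-,s^++1]$ contains no jump. It is a function of $z^{(r)}$, and $\Pr[\omega\ne\omega_0]\le\rho(K^4+1)=O(1/n)$.

Given $z$, put $y=z^{(r+1)}$. With probability at least $\rho/(2K)=n/(2N)$, we have $t_k=y$ and the only jump in that interval is $s_y(T)+1$. The type is then a target. Its view is still $\omega_0$, since this jump changes only flags $(y,s)$ with $s>s_y(T)$.

Under our conditioning, the expectation on the right is thus at least $\frac n{2N}\mathbb Ef(\omega_0,z^{(r+1)}-1)$. Apply Lemma 8. ∎

### 4.3 The instance

Let
$$Q_0=2^{N^3},\qquad Q_{\ell+1}=Q_\ell^{200},\qquad q_{c,z}=Q_{cK+z}\ \ (z\ge-1),\qquad W=Q_{(R+1)K}.$$
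Market $c$ has $W/q_{c,z}$ items of each type $(z,e,t)$. For victim types, their nominal value is $q_{c,z}$. Then $m\le W\le\mathcal V/n$ and $\log\log m=O(RK)=2^{O(n)}$. In particular, $\log m\le Q_0$ and $n=\Omega(\log\log\log m)$.

Fix a player $k$, a market $c$ and a level $y\in\{0,\dots,K-1\}$, and put $L=q_{c,y-1}^3$. Split the market into $W/q_{c,y}$ *cells* according to item number modulo $W/q_{c,y}$. For each cell, build a gadget as follows.

A *test for $i$* consists of a market earlier than $c$, an ordered pair of types differing only in $t_i$, and a multiple $\alpha\in(0,1]$ of $\eta/4$. Create one envelope for every $T\subseteq[N]-k$ and every choice of a test for each $i\in T$. This gives $2^{O(N^2\log N)}\le Q_0$ envelopes. The message lists the first $L$ items of the cell that are $(T,k)$-targets with $t_k=y$, padded to $L^2$ bits.

Each of the at most $L^3$ key bits gives a question. Sides 0 and 1 are its two named blocks, of size $L^5$ and with quota $\alpha L^5$. Side 2 has quota $L^7$. It is a union of new unpaired blocks: one of size $L^8$ for each type in each earlier market.

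Let $C$ consist of the items of the cell with $t_k=y$ and no label of $k$. Given $\xi$, decrypt every envelope using the chosen sides as key bits, reading 2 as 0, and parse each result as $L$ item numbers. Let $A(\xi)$ be the set of listed items that lie in $C$. Lemma 10 gives the gadget's valuation.

A gadget uses at most $L^{12}$ items of any one type in an earlier market. Since $q_{c,y}=q_{c,y-1}^{200}$, the gadgets for $(k,c,y)$ together use at most $W/q_{c,y-1}^2$ items of that type, and have total value at most $W/Q_0$. That type has at least $W/q_{c,y-1}$ items, and there are $NRK\le Q_0/4$ triples $(k,c,y)$.

Hence the blocks can be chosen disjoint while leaving a quarter of every type unlabelled, and all gadgets together have value at most $W$.

A player's valuation is the sum of her gadgets and her additive values for owned items. The summands have disjoint ground sets, so the valuation is submodular and her demand separates over them.

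Finally, add *dummy* buyers with additive value 1 for every item, bringing the number of buyers to $mn^2N^2$. They contribute at most $m$ to the welfare.

### 4.4 Analysis

**Players rarely see a price below 1.** With probability at least $1-1/n$, no player is among the last $mnN$ arrivals. At each earlier step, the arrival is a player with conditional probability at most $1/(mn)$. A dummy who sees a price below 1 buys an item. So the first player to see such a price does so at one of the first $m$ steps having one.

Thus the probability that any player sees a price below 1 is at most $2/n$. This event contributes $O(\mathcal V/n)$ to the expected welfare. It remains to prove (6) with $X_k$ counted only when all of $k$'s prices are at least 1.

**Which players the prices depend on.** Fix the order, let $S$ be the set of players before $k$, and condition on $I_S$. Let $F_c(\tau,x)$ be the fraction of the class of type $\tau$ in market $c$ that is priced at most $x$.

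Call market $c$ *open* if $F_c(\tau,q_{c,K-1}^2)\ge\eta$ for some $\tau$. Call player $i$ *audible* in $c$ if
$$F_c(\tau,x)\ge F_c(\tau',\Gamma x)+\eta\tag{7}$$
for some $x\le q_{c,K-1}^2$ and some types $\tau,\tau'$ differing only in $t_i$. Only players in $S$ can be audible.

Call $c$ *good* if it is open, some earlier market is open, and every player audible in $c$ is audible in an earlier market. At most $N+1$ open markets are not good. So markets that are not good contribute $O(\mathcal V/(nN))$ to $\mathbb EX_k$.

**Player $k$ opens an envelope.** Let $c$ be good, and let $T$ be its set of audible players. For each $i\in T$, take a witness to (7) in an earlier market. Choose $\alpha$ between the two $F$-values, at distance at least $3\eta/8$ from each. This selects one envelope in every gadget of $k$ about $c$.

Except with unconditional probability at most $\eta$, the following hold for all such gadgets in all good markets.

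- In each block of the selected envelope, the fraction priced at most $x$ (first block) or at most $\Gamma x$ (second block) is within $\eta/8$ of its expectation.
- Every side 2 has at least $L^7$ items priced at most $L$.
- The cell has at most $L$ items with $z\ge y$.

The first two statements follow from Lemma 9 and Hoeffding's inequality, using the earlier open market for the second. The third fails for a given cell with probability at most $(2N^{2N})^L/L!\le2^{-L}$. The union bounds are valid because $\log m\le Q_0\le L^{1/3}$.

Consider a question of the selected envelope. Its witness has $1\le x\le L$. The first block costs at most $L^5x$. The second costs at least $(\eta/4)L^5\Gamma x=NL^5x/4$, and side 2 costs at least $L^7$. By Lemma 10(i), the first block is chosen, so the envelope is decrypted correctly.

By Lemma 10(ii), player $k$ therefore buys every unlabelled $(T,k)$-target priced at most $\Gamma^{2N}q_{c,t_k-1}<L/2$. For a uniform victim type $\tau$, define
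$$y_c=\mathbb E_\tau\big[\mathbf 1_{(T,k)\text{-target}}\,F_c(\tau,\Gamma^{2N}q_{c,t_k-1})\big].$$
Set $y_c=0$ if $c$ is not good or if $k$ sees a price below 1. Lemma 9 gives
$$\mathbb EY_k\ge\frac{\mathcal V}{4R}\,\mathbb E\sum_cy_c-\eta\mathcal V.\tag{8}$$

**Comparison with her own purchases.** Obtain $\tau_T$ from $\tau$ by setting $t_i=\bot$ for all $i\notin T$. Its class depends only on the $T$-view $\omega$ of $\tau$. So we may define $f(\omega,x)=F_c(\tau_T,\Gamma^Nq_{c,x})$.

Players outside $T$ are inaudible in $c$. Changing their coordinates one at a time gives
$$F_c(\tau,q_{c,x})-N\eta\ \le\ f(\omega,x)\ \le\ F_c(\tau,\Gamma^{2N}q_{c,x})+N\eta.$$
By Lemma 11,
$$\mathbb E_\tau F_c(\tau,q_{c,z})\le\frac{4N}n\,y_c+O(1/n).$$
Player $k$ buys an owned item only if its price is at most its nominal value. So market $c$ contributes at most $\mathcal V/(2NR)$ times this quantity to $\mathbb E[X_k\mid I_S]$. Summing over markets and using (8) proves (6). The expected welfare is $O(\mathcal V/n)$, which proves Theorem 2. ∎

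## 5. Proof of Theorem 3

### 5.1 The instance

Keep $n$ and $K$, and now set
$$N=n,\quad\kappa=3n+1,\quad G=\kappa K,\quad R=n^22^n(G+1),\quad\eta=n^{-2},\quad\Gamma=2^{n^3},$$
and $M_c=\Gamma^{2G(R+1-c)}$. The players are the only buyers.

A type is a pair $(U,z)$ with $U\subseteq[n]$ and $0\le z<K$. Its $S$-view is $(U\cap S,z^{(|U\cap S|)})$, so $(U,z)$ and $(U-i,z)$ are $i$-neighbours. Put
$$h(U,z)=\kappa z+3|U|<G,\qquad h_T(z)=h(T,z^{(|T|)}).$$
Then $h_{T+k}(z)\ge h_T(z)+3$ for $k\notin T$.

Market $c$ has $M_c\Gamma^{-h(U,z)}$ items of type $(U,z)$. The victim types have $U=[n]$ and nominal value $\Gamma^{h(U,z)}/M_c$. Thus $\mathcal V=RK$ and $\log m=2^{O(n)}$.

For $i\in T$ and $g\in\{0,\dots,G\}$, a *test for $(T,i,g)$* consists of:

- a market $c'$ and a string $z'$;
- an integer $s\in[0,G]$ with $s\ge h_T(z')-g$;
- an ordering of the types $(T,z'^{(|T|)})$ and $(T-i,z'^{(|T|)})$.

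Its *unit value* is $x=\Gamma^s/M_{c'}$.

A *family* specifies $k$, $T\not\ni k$, $c$, $g$, $z$, and for each $i\in T$ a test for $(T,i,g)$ in a market earlier than $c$. Consider the items of market $c$ with $(T+k)$-view $(T+k,z^{(|T|+1)})$; their number is fixed. The family has that many envelopes for $k$, and the $\ell$-th message is the number of the $\ell$-th such item. Each envelope has *bid*
$$a=\Gamma^{h_{T+k}(z)-g-2}/M_c.$$
Its blocks for a test of unit value $x$ have size $\Gamma a/x$. This is an integer at least $\Gamma$, because $M_{c'}/M_c\ge\Gamma^{2G}$.

The bids of a family sum to at most $2^nK\Gamma^{-g-2}$. Its blocks therefore have total value at most $2^{O(n)}\Gamma^{-g-1}$. Since $s+g\ge h_T(z')$, they use at most a $2^{O(n)}/\Gamma$ fraction of any type. There are $2^{O(n^2)}$ families. So all blocks can be chosen disjoint, and all bids and blocks together have value at most 1. No block has a victim type.

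Player $k$ has one clause for each choice of one named block from each of her pairs. The clause gives nominal values to her owned items and unit values to the items of the chosen blocks. It also decrypts each envelope with the chosen names and adds the envelope's bid to the resulting item, provided that this item exists and has no label of $k$. Her valuation is the maximum of these clauses.

A clause $w$ supporting her demand set maximizes $\sum_j(w_j-p_j)_+$ over all clauses. She buys every item with $w_j>p_j$ and none with $w_j<p_j$.

### 5.2 Analysis

Fix the order, let $S$ be the set of players before $k$, and condition on $I_S$. For $T\subseteq S$, let $\phi_c(T,z,s)$ be the average of $(1-p_jM_c/\Gamma^s)_+$ over the class of market $c$ with view $(T,z^{(|T|)})$.

Call $(T,i,g)$ *audible* in $c$ if
$$|\phi_c(T,z,s)-\phi_c(T-i,z,s)|\ge\eta$$
for some $z$ and some integer $s\in[0,G]$ with $s\ge h_T(z)-g$. Call $c$ *good* if every triple audible in it is audible in an earlier market. At most $n2^n(G+1)=R/n$ markets are not good.

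By Lemma 9 and Hoeffding's inequality, except with probability $\eta$, every block of $k$ has an average of $(1-p_j/x)_+$ within $\eta/4$ of its class average. Here $x$ is the block's unit value.

Fix a good market $c$. Let $g(T)$ be the least $g$ for which $(T,i,g)$ is audible in $c$ for every $i\in T$. Thus $g(\emptyset)=0$, and we put $g(T)=\infty$ if there is no such $g$.

Suppose $g(T)$ is finite. Choose witnessing tests in earlier markets, ordered so that the first type has the larger $\phi$. In the corresponding envelopes, switching from a second block to a first gains at least $\Gamma a\eta/2$ in utility. It loses at most $a$ by moving the bid. So her optimal clause decrypts these envelopes correctly. It gives every unlabelled victim with string $z$ a value of at least $\Gamma^{A_T(z)}/M_c$, where
$$A_T(z)=h_{T+k}(z)-g(T)-2.$$

Suppose $g(T)>0$. Audibility is monotone in $g$, so some $i\in T$ has $(T,i,g)$ inaudible for all $g<g(T)$. As $A_T(z)\ge h_T(z)-g(T)+1$, deleting $i$ changes $\phi_c(T,z,s)$ by less than $\eta$ for all integers $s\in[0,G]$ with $s\ge A_T(z)$.

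Starting from $S$, repeat this deletion until reaching a set $T_0$ with $g(T_0)=0$. Let $r=|T_0|$, and let $A(z)$ be the maximum of $A_T(z)$ along this chain. The chain does not depend on $z$. We have $\kappa z^{(r+1)}\le A(z)\le\kappa(z+1)$, and
$$|\phi_c(S,z,s)-\phi_c(T_0,z,s)|\le n\eta\qquad\text{for }A(z)\le s\le G.$$
Lemma 8, applied to $f(y,x)=\phi_c(T_0,y,\kappa(x+1))$, now gives
$$\mathbb E_z\,\phi_c(S,z,\kappa(z+1))\le2\,\mathbb E_z\,\phi_c(S,z,A(z))+O(1/n).\tag{9}$$

An owned item has nominal value $\Gamma^{\kappa(z+1)-1}/M_c$, so $k$ buys it with probability at most $2\phi_c(S,z,\kappa(z+1))$. She buys an unlabelled victim with probability at least $\phi_c(S,z,A(z))-\eta$.

She owns a $1/(2n)$ fraction of each victim type, and half of each victim type is unlabelled. Summing (9) over the good markets and bounding the others trivially gives
$$\mathbb EX_k\le\frac4n\,\mathbb EY_k+O(\mathcal V/n^2).$$
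This proves (6). The expected welfare is $O(\mathcal V/n)$ and $n=\Omega(\log\log m)$, which proves Theorem 3. ∎

## References

- [AAP93] B. Awerbuch, Y. Azar, S. Plotkin. Throughput-competitive on-line routing. FOCS 1993.
- [AKS21] S. Assadi, T. Kesselheim, S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: breaking the logarithmic barrier. SODA 2021.
- [AS19] S. Assadi, S. Singla. Improved truthful mechanisms for combinatorial auctions with submodular bidders. FOCS 2019.
- [BGN03] Y. Bartal, R. Gonen, N. Nisan. Incentive compatible multi unit combinatorial auctions. TARK 2003.
- [D07] S. Dobzinski. Two randomized mechanisms for combinatorial auctions. APPROX 2007.
- [D16] S. Dobzinski. Breaking the logarithmic barrier for truthful combinatorial auctions with submodular bidders. STOC 2016.
- [DKLRS24] P. Dütting, T. Kesselheim, B. Lucier, R. Reiffenhäuser, S. Singla. Online combinatorial allocations and auctions with few samples. FOCS 2024.
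- [DNS06] S. Dobzinski, N. Nisan, M. Schapira. Truthful randomized mechanisms for combinatorial auctions. STOC 2006.
- [FGL15] M. Feldman, N. Gravin, B. Lucier. Combinatorial auctions via posted prices. SODA 2015.
- [GSW25] R. Ghuge, S. Singla, Y. Wang. Single-sample and robust online resource allocation. arXiv, May 2025.
- [HU14] M. Hardt, J. Ullman. Preventing false discovery in interactive data analysis is hard. FOCS 2014.
- [KMVV13] R. Kumar, B. Moseley, S. Vassilvitskii, A. Vattani. Fast greedy algorithms in MapReduce and streaming. SPAA 2013.
- [KRTV13] T. Kesselheim, K. Radke, A. Tönnis, B. Vöcking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. ESA 2013.
- [KV12] P. Krysta, B. Vöcking. Online mechanism design (randomized rounding on the fly). ICALP 2012.
- [RS26] A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.
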